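\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\mm}{\mathfrak m}
\newcommand{\lbar}{\overline{\ell}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\mult}{mult}
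\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Approximating rational points on fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a rational point of a smooth projective variety over a number field. In 2007, McKinnon conjectured that the best rational approximations to $P$ can be found on a curve. For surfaces, Vojta's conjecture implies this after a finite extension of the ground field. We show unconditionally that in every dimension at least four there are counterexamples which remain counterexamples over every finite extension and at every place. We also give examples of arbitrarily large dimension in which, over every finite extension, no subvariety of codimension three contains the best approximations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The rate at which a point can be approximated by rational points depends on its field of definition. A fraction of height $H$ stays at distance $\gg H^{-1}$ from any other fixed rational number. For a real algebraic irrational number, the theorems of Dirichlet and Roth show that the correct exponent is $-2$. For a real algebraic point of $\PP^n$ lying on no rational hyperplane, the theorems of Dirichlet and Schmidt show that it is $-\frac{n+1}{n}$. In each case the advantage of an irrational point is lost once its coordinates are adjoined to the ground field.

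McKinnon \cite{M} and McKinnon and Roth \cite{MR} extended these exponents to a projective variety $X$ over a number field $k$, with a place $v$ and an ample $\Q$-divisor $A$. To a sequence of distinct rational points $x_i$ converging $v$-adically to $P$, they attach the infimum $\alpha(\{x_i\},P,A)$ of the numbers $\gamma$ for which $\dist_v(P,x_i)^\gamma H_A(x_i)$ is bounded. A smaller value means a better approximation.

\begin{definition}
The \emph{approximation constant} $\alpha(P,A)$ is the infimum of $\alpha(\{x_i\},P,A)$ over all such sequences. For a subvariety $Z$ through $P$, we write $\alpha(P,A|_Z)$ for the infimum over the sequences contained in $Z$.
\end{definition}

This paper concerns the following conjecture, often called the Coba conjecture.

\begin{conjecture}[{\cite[Conjecture 2.7]{M}, in the form given in \cite{LMS}}]\label{conj:coba}
Let $X$ be a smooth projective variety over a number field $k$, let $P\in X(k)$, and let $A$ be an ample $\Q$-divisor. If $\alpha(P,A)$ is finite, then $\alpha(P,A|_C)=\alpha(P,A)$ for some curve $C$ through $P$.
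\end{conjecture}

The conjecture is known for many split rational surfaces \cite{M,Ca,MR2}, for cubic hypersurfaces containing a rational line \cite{M3}, for certain toric varieties \cite{Hu}, and on the open orbits of certain wonderful compactifications \cite{MMS}. McKinnon and Satriano \cite{MS} deduced it for smooth split toric surfaces from Vojta's conjecture. Lehmann, McKinnon, and Satriano \cite{LMS} did the same for all split surfaces. Thus, granting Vojta's conjecture, Conjecture~\ref{conj:coba} holds on every smooth projective surface after a finite extension of $k$. They also proposed a framework for higher dimensions, based on the Minimal Model Program.

Allowing a finite extension is natural. The rational curves supplied by birational geometry exist a priori only over $\overline k$, and the curve of best approximation can change with the field \cite{MS}. So the geometric question behind Conjecture~\ref{conj:coba} is whether it holds once the ground field is large enough. Our main theorem is that it does not.

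\begin{theorem}\label{thm:fourfold}
There are a smooth projective rational fourfold $X$ over $\Q$, a point $P\in X(\Q)$, an ample $\Q$-divisor $A$, and a number field $k$ with the following property. Over every finite extension $\ell$ of $k$, and at every place of $\ell$, we have
\[
\alpha(P,A)\leq \tfrac67,\qquad\text{while}\qquad \alpha(P,A|_C)\geq 1
\]
for every curve $C\subseteq X_\ell$ through $P$.
\end{theorem}

The theorem is unconditional, and $X$, $P$, and $A$ do not depend on $\ell$ or on the place. The variety $X$ is a compactification of $\A^4$ and $P$ is the origin. In particular $P$ lies on rational curves defined over $\Q$, as the original formulation in \cite{M} requires. By enlarging $k$ we may also assume that $X_k$ is split, meaning that the Galois action on its geometric Picard group is trivial.

\begin{corollary}\label{cor:alldim}
In every dimension at least four, there is a counterexample to Conjecture~\ref{conj:coba} over a number field which remains a counterexample over every finite extension and at every place.
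\end{corollary}

One might try to save the conjecture by allowing surfaces, or subvarieties of some other bounded dimension, in place of curves. This also fails.

\begin{theorem}\label{thm:higher}
Let $p$ be an odd prime. There are a smooth projective rational variety $X$ of dimension $p+1$ over $\Q$, a point $P\in X(\Q)$, an ample $\Q$-divisor $A$, a number field $k$, and a number $\eta>0$ with the following property. Over every finite extension $\ell$ of $k$, and at every place of $\ell$, we have
\[
\alpha(P,A)\leq 1-\eta,\qquad\text{while}\qquad \alpha(P,A|_Z)\geq 1
\]
for every subvariety $Z\subseteq X_\ell$ through $P$ of codimension at least three.
\end{theorem}

We outline the proof of Theorem~\ref{thm:fourfold}. Consider a point of $\PP^2$ defined over a cyclic cubic field in which $v$ splits, and lying on no rational line. Its approximation constant is $\frac23$, while along any curve the constant is at least $1$. Gluing the point to its conjugates makes it rational. However, the gap between $\frac23$ and $1$ disappears as soon as the ground field contains the cubic field.

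We therefore use a whole family of twisted planes through one rational point. The family is parametrized by an elliptic curve $B$ of positive rank with an endomorphism $\varphi$ of degree three, and the plane over $b$ is twisted by the fibre $\varphi^{-1}(b)$. By the Mordell--Weil theorem, $\varphi$ is never surjective on $B(\ell)$. So no number field untwists all of the planes.

The main difficulty is that a complete family of planes through a fixed point has to degenerate, and the degenerate members contain new rational curves through that point. We control these by realizing the planes as graphs of the functions
\[
y=\frac{u^{m+1}}{1+su},
\]
where $u$ is the norm form and $s$ is a function on $B$. These functions have degree $m+1$ in $u$, but they all agree modulo $u^{m+2}$. This one extra order of tangency lets the twisted planes beat the new curves by a factor of $\frac{m+1}{m+2}$. The outcome is a singular threefold, and a general construction transfers its approximation properties to a smooth fourfold.

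\begin{remark}
In \cite{LMS} there is also a weaker conjecture, which asks only that the best approximations lie on a proper subvariety. Our examples satisfy it, since every sequence with constant less than $1$ eventually lies on one fixed hypersurface. Theorem~\ref{thm:higher} shows that ``proper'' cannot be strengthened to ``of codimension at least three'', even after a finite extension. In particular, no induction on dimension can lead from the weaker conjecture to Conjecture~\ref{conj:coba}.
\end{remark}

Section~\ref{sec:prelim} fixes notation and recalls a lower bound for approximation constants. Section~\ref{sec:general} explains how to pass from singular varieties to smooth ones. Section~\ref{sec:examples} constructs the singular examples and proves the results above.

\section{Preliminaries}\label{sec:prelim}

Let $\ell$ be a number field and $v$ a place of $\ell$, with a fixed extension to $\lbar$. We normalize the absolute values of $\ell$ so that the product formula holds without multiplicities, and we write $\|\cdot\|_v$ for the maximum norm. Heights are logarithmic and relative to $\ell$. That is, the height of an $\lbar$-point is $[\ell:\Q]$ times its absolute height. Liouville's inequality then reads
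\begin{equation}\label{eq:liouville}
-\log|\xi|_v\leq[\ell(\xi):\ell]\,h(\xi)\qquad(0\neq\xi\in\lbar).
\end{equation}
Implied constants may depend on $\ell$, $v$, and the sequence under discussion, but not on the term of the sequence.

It will be convenient to approximate finite subschemes as well as points. Approximation constants of closed subschemes were studied by Rollick \cite{Ro}; we need only the definition.

Let $W$ be a projective scheme over $\ell$, let $L$ be an ample $\Q$-line bundle, and let $\Sigma\subset W$ be a finite closed subscheme. Choose generators $g_1,\dots,g_a$ of its ideal on an affine neighbourhood. For $w$ outside $\Sigma$ and $v$-adically close to it, put
\[
\lambda_\Sigma(w)=-\log\max_j|g_j(w)|_v .
\]
Other choices change $\lambda_\Sigma$ by a bounded amount near $\Sigma$.

\begin{definition}\label{dfn:alpha}
A sequence of distinct points $w_i\in W(\ell)$ outside $\Sigma$ \emph{approximates} $\Sigma$ if it converges $v$-adically to a point of $\Sigma$. For such a sequence we set
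\[
\alpha(\{w_i\},\Sigma,L)=\limsup_{i\to\infty}\frac{h_L(w_i)}{\lambda_\Sigma(w_i)}.
\]
We let $\alpha(\Sigma,L)$ be the infimum of these numbers. We let $\alpha_r(\Sigma,L)$ be the infimum over the sequences whose Zariski closure has dimension at most $r$. The infimum of the empty set is $\infty$.
\end{definition}

If $\Sigma$ is a reduced point $P$, then $\lambda_P=-\log\dist_v(P,\cdot)+O(1)$, and we recover the constants of the introduction. We use the same notation when $P$ is only an $\lbar$-point. Passing to a subsequence cannot increase $\alpha$, so we may do so freely when proving lower bounds.

The following estimate is due to McKinnon and Roth; it is the volume bound for their invariant $\beta$ \cite[\S\S4--6]{MR}. We include a proof of the form that we need.

\begin{lemma}\label{lem:MR}
Let $Z\subseteq\PP^n_\ell$ be a geometrically integral subvariety of dimension $r\geq1$, and let $e\in Z(\lbar)$ have multiplicity $\mu$. If $\{x_i\}\subseteq Z(\ell)$ approximates $e$ and is Zariski dense in $Z$, then
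\[
\alpha(\{x_i\},e,\OO(1))\geq\frac r{r+1}\Bigl(\frac{\deg Z}{\mu}\Bigr)^{1/r}.
\]
\end{lemma}

\begin{proof}
Put $\theta=(\deg Z/\mu)^{1/r}$. The forms of degree $D$, restricted to $Z$, make up a space of dimension $M=(\deg Z)D^r/r!+O(D^{r-1})$. Over $\lbar$, choose a basis $F_1,\dots,F_M$ adapted to the filtration by powers of the maximal ideal $\mm\subset\OO_{Z,e}$, and let $a_j$ be the order of $F_j$. For each $t\geq1$, the number of $j$ with $a_j<t$ is at most
\[
\length(\OO_{Z,e}/\mm^t)=\mu t^r/r!+O(t^{r-1}).
\]
Summing over $1\leq t\leq\theta D$ gives
\[
\sum_j a_j\geq\frac r{r+1}\,\theta DM-O(D^r).
\]

We now apply the subspace theorem \cite[Theorem 7.2.2]{BG}. It says that for independent linear forms $F_1,\dots,F_M$ over $\lbar$, the points $\xi\in\PP^{M-1}(\ell)$ outside finitely many hyperplanes satisfy
\[
\sum_j-\log\bigl(|F_j(\xi)|_v/\|\xi\|_v\bigr)\leq(M+1)h(\xi).
\]
The embedding of $Z$ in $\PP^{M-1}$ by forms of degree $D$ is nondegenerate, so infinitely many $x_i$ avoid these hyperplanes. For those $i$,
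\[
\Bigl(\sum_j a_j\Bigr)\lambda_e(x_i)\leq(M+1)D\,h(x_i)+O(1).
\]
The lemma follows by letting $i\to\infty$ and then $D\to\infty$.
\end{proof}

We will combine this with a bound for multiplicities at the coordinate points.

\begin{lemma}\label{lem:vertices}
Let $e_0,\dots,e_n$ be the coordinate points of $\PP^n_{\lbar}$, and let $Z$ be an integral subvariety of dimension $r\geq1$. Then $\sum_j\mult_{e_j}Z\leq(r+1)\deg Z$.
\end{lemma}

\begin{proof}
Use a one-parameter subgroup of the diagonal torus to degenerate $Z$ flatly to a scheme $Z_0$ defined by a monomial ideal. The torus fixes each $e_j$, so semicontinuity gives
\[
\length(\OO_{Z,e_j}/\mm^t)\leq\length(\OO_{Z_0,e_j}/\mm^t)
\]
for all $t$. The $r$-cycle of $Z_0$ is a sum of $\deg Z$ coordinate $r$-planes, with repetitions allowed. Comparing the coefficients of $t^r$ shows that $\mult_{e_j}Z$ is at most the number of these planes through $e_j$. Each plane contains exactly $r+1$ coordinate points.
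\end{proof}

\section{General Results}\label{sec:general}

In this section we show that the approximation of a finite subscheme of an arbitrary projective variety can be reproduced, up to a small error, at a rational point of a smooth variety of one more dimension.

\begin{theorem}\label{thm:smooth}
Let $W$ be a reduced projective scheme of pure dimension $d\geq1$ over $\Q$. Let $L$ be an ample $\Q$-line bundle and $\Sigma\subset W$ a nonempty finite closed subscheme. Fix $\epsilon>0$ and an integer $R\geq1$.

Then there are a smooth projective variety $X$ over $\Q$, containing $\A^{d+1}$ as a dense open subset, and an ample $\Q$-divisor $A$ on $X$ with the following property. If $P$ is the origin, then over every number field and at every place we have
\begin{enumerate}
\item $\alpha(P,A)\leq(1+\epsilon)\,\alpha(\Sigma,L)$;
\item $\alpha_r(P,A)\geq\min\{R,\alpha_r(\Sigma,L)\}$ for every $r$.
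\end{enumerate}
\end{theorem}

We will map an open subset of $W$ onto a hypersurface in $\A^{d+1}$, and then choose $A$ so that points off this hypersurface approximate $P$ badly. The map may identify conjugate points of $W$, and so create new rational points. We must choose it so that these new points also approximate $P$ badly.

\subsection{Projecting to a hypersurface}
Let $\II$ be the ideal sheaf of $\Sigma$. We may multiply $L$ and $R$ by the same positive integer, provided that we divide $A$ by it at the end. We may therefore assume that $L$ is a very ample line bundle, that $\II\otimes L$ is globally generated, and that its sections separate the geometric points of $W\smallsetminus\Sigma$.

Choose $s_0\in H^0(W,L)$ which vanishes at no point of $\Sigma$ and does not vanish identically on any component of $W$. Choose $s_1,\dots,s_M$ spanning $H^0(W,\II\otimes L)$, with $M\geq d+1$ and with $s_1,\dots,s_{d+1}$ general. Let $E$ be the exceptional divisor of the blow-up of $\II$. Both $E$ and $\{s_0=0\}$ have dimension $d-1$, so generality gives the following.
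\begin{enumerate}
\item[(a)] The sections $s_0,\dots,s_d$ have no common zero on $W$.
\item[(b)] Viewed as sections of $L(-E)$ on the blow-up, $s_1,\dots,s_d$ have no common zero on $E$.
\item[(c)] The sections $s_1,\dots,s_{d+1}$ have no common zero outside $\Sigma$.
\end{enumerate}

Put $W_0=\{s_0\neq0\}$, $y_i=s_i/s_0$, and $z=(y_1,\dots,y_d)$. The $y_i$ generate $\II$ on $W_0$ and separate the geometric points of $W_0\smallsetminus\Sigma$. By (a), the map $(s_0:\dots:s_d)$ is a finite morphism. Hence $z\colon W_0\to\A^d$ is finite, and
\begin{equation}\label{eq:heightz}
h(z(w))=h_L(w)+O(1).
\end{equation}
Let $\kappa$ bound the number of geometric points in a fibre of $z$.

List the pairs $(i,j)$ with $1\leq i\leq M$ and $1\leq j\leq d$ as $(i_a,j_a)$ for $1\leq a\leq Md$. Choose integers $0=n_0<n_1<\dots<n_{Md}$ such that
\begin{equation}\label{eq:lacunary}
n_{a+1}>R\,(n_a+2\kappa^2),
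\end{equation}
and define
\[
t=y_{d+1}+\sum_{a=1}^{Md}y_{i_a}\,y_{j_a}^{\,n_a},\qquad
\psi=(z,t)\colon W_0\longrightarrow\A^{d+1}.
\]
Since $z$ is finite, so is $\psi$. Its image is a closed hypersurface $\{f=0\}$, which is finite over $\A^d$. By (c), the preimage of the origin $P$ is the support of $\Sigma$.

By (b) and compactness, $\|z(w)\|_v$ is comparable to $\max_{i\leq M}|y_i(w)|_v$ for $w\in W(\ell_v)$ near $\Sigma$. Since $t\in\II$, such $w$ satisfy
\begin{equation}\label{eq:distpsi}
\lambda_P(\psi(w))=\lambda_\Sigma(w)+O(1).
\end{equation}

\begin{lemma}\label{lem:lift}
Fix $\ell$ and $v$. Consider the $\ell$-points $(z,t)$ of $\{f=0\}$ such that
\[
\|z\|_v\leq\exp(-h(z)/R).
\]
All but finitely many of them lie in $\psi(W_0(\ell))$.
\end{lemma}

\begin{proof}
Put $H=h(z)$. By Northcott's theorem we may assume that $H$ is large, and in particular that $z\neq0$. It is enough to show that $(z,t)$ has only one preimage in $W_0(\lbar)$, since that preimage is then Galois invariant.

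Suppose that $w\neq w'$ are two preimages. Put $\delta_0=y_{d+1}(w)-y_{d+1}(w')$ and $\delta_a=y_{i_a}(w)-y_{i_a}(w')$ for $a\geq1$. Then
\begin{equation}\label{eq:relation}
\delta_0+\sum_{a\geq1}\delta_a\,z_{j_a}^{\,n_a}=0 .
\end{equation}
Some $y_i$ separates $w$ from $w'$, and some $z_j$ is nonzero. So \eqref{eq:relation} has a nonzero term. Let $a$ be the index of the first one, which cannot be the last term.

The points $w$ and $w'$ have degree at most $\kappa$ over $\ell$, and $h(\delta_a)\leq2H+O(1)$ by \eqref{eq:heightz}. By \eqref{eq:liouville}, the term of index $a$ has absolute value
\[
\gg\exp\bigl(-(2\kappa^2+n_a)H\bigr).
\]
On the other hand, the $y_i$ are integral over $\Q[y_1,\dots,y_d]$ and $\|z\|_v\leq1$, so all the $|\delta_b|_v$ are bounded. Hence each later term has absolute value $\ll\exp(-n_{a+1}H/R)$. By \eqref{eq:lacunary}, this contradicts \eqref{eq:relation} once $H$ is large.
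\end{proof}

\subsection{Choosing a smooth model}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
By resolution of singularities, there is a smooth projective compactification $X$ of $\A^{d+1}$ over $\Q$ on which $z$ and $f$ extend to morphisms $z\colon X\to\PP^d$ and $f\colon X\to\PP^1$. Fix a very ample divisor $A_1$ on $X$. For rational $\delta>0$, the class
\[
A=z^*\OO(1)+R\,f^*\OO(1)+\delta A_1
\]
is ample. For a point $Q$ of $\A^{d+1}$ we have
\begin{equation}\label{eq:heightA}
h_A(Q)=h(z(Q))+R\,h(f(Q))+\delta\,h_{A_1}(Q)+O(1).
\end{equation}
On $\A^{d+1}$, the embedding defined by $A_1$ is given by polynomials, and $\psi$ is given by polynomials in the $y_i$. So there is a constant $c>0$, independent of $\ell$ and $v$, such that $h_{A_1}(\psi(w))\leq c\,h_L(w)+O(1)$ on $W_0$. We choose $\delta\leq\epsilon/c$.

If $\{w_i\}$ approximates $\Sigma$, then a subsequence of $\{\psi(w_i)\}$ approximates $P$. Since $f\circ\psi=0$, equations \eqref{eq:heightz} and \eqref{eq:heightA} give $h_A(\psi(w_i))\leq(1+\epsilon)h_L(w_i)+O(1)$. Together with \eqref{eq:distpsi}, this proves (1).

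For (2), let $\{Q_i\}$ approximate $P$ with $\alpha(\{Q_i\},P,A)<R$, and suppose that its Zariski closure has dimension at most $r$. Since $f(P)=0$, every large $i$ with $f(Q_i)\neq0$ satisfies
\[
h(f(Q_i))\geq-\log|f(Q_i)|_v\geq\lambda_P(Q_i)-O(1).
\]
By \eqref{eq:heightA}, there are only finitely many such $i$. Equation \eqref{eq:heightA} also shows that $h(z(Q_i))\leq-R\log\|Q_i\|_v$ for large $i$. So Lemma~\ref{lem:lift} applies, and for large $i$ we have $Q_i=\psi(w_i)$ with $w_i\in W_0(\ell)$.

Since $\psi$ is finite, after passing to a subsequence the $w_i$ approximate $\Sigma$, and their Zariski closure has dimension at most $r$. Finally $h_A(Q_i)\geq h_L(w_i)-O(1)$, so \eqref{eq:distpsi} gives
\[
\alpha(\{Q_i\},P,A)\geq\alpha(\{w_i\},\Sigma,L)\geq\alpha_r(\Sigma,L).\qedhere
\]
\end{proof}

\section{Fourfolds and Higher Dimensions}\label{sec:examples}

Fix an odd prime $p$, and put $n=p-1$ and $\Gamma=\Z/p\Z$. Fourfolds correspond to $p=3$.

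\subsection{Twisted projective spaces}
Index the coordinates of $\PP^n$ by $\Gamma$, and let $\Gamma$ act by $(\gamma\cdot x)_j=x_{j+\gamma}$. This action permutes the coordinate points $e_0,\dots,e_n$ simply transitively. We abbreviate $\lambda_{e_0}$ to $\lambda$.

For a continuous homomorphism $\chi\colon\Gal(\lbar/\ell)\to\Gamma$, put
\[
V_\chi=\{x\in\lbar{}^{\,p}\mid\sigma(x)=\chi(\sigma)\cdot x\text{ for all }\sigma\}.
\]
We call a point of $\PP^n(\lbar)$ \emph{$\chi$-rational} if it is represented by a vector of $V_\chi$. By Galois descent, $V_\chi$ is an $\ell$-form of $\lbar{}^{\,p}$. So a linear change of coordinates over $\lbar$ identifies the $\chi$-rational points with $\PP^n(\ell)$. It changes heights and logarithmic distances by bounded amounts.

Suppose that $\chi\neq0$. It cuts out a cyclic extension $K/\ell$ of degree $p$. If $\tau\in\Gal(K/\ell)$ satisfies $\chi(\tau)=1$, then
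\begin{equation}\label{eq:Vchi}
V_\chi=\{(\xi,\tau\xi,\dots,\tau^n\xi)\mid\xi\in K\}.
\end{equation}
In particular, no coordinate of a $\chi$-rational point vanishes. We say that $\chi$ is \emph{split at $v$} if $v$ splits completely in $K$.

The first part of the next lemma is the classical construction of approximations from units; compare \cite{Pe}.

\begin{lemma}\label{lem:twisted}
There is a constant $c_p$ with $n/p<c_p\leq1$ and $c_3=1$ such that the following hold for all $\ell$, $v$, and $\chi$.
\begin{enumerate}
\item If $\chi$ is nonzero and split at $v$, there are $\chi$-rational points $x^{(i)}$ converging to $e_0$ with $h(x^{(i)})=ni+O(1)$ and $\lambda(x^{(i)})=pi+O(1)$.
\item Let $x^{(i)}\neq e_0$ be $\chi$-rational points converging to $e_0$. Suppose that $\chi=0$, or that their Zariski closure has dimension at most $p-2$. Then
\[
\limsup_{i\to\infty} h(x^{(i)})/\lambda(x^{(i)})\geq c_p.
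\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The functions $\xi\mapsto|\tau^j\xi|_v$ are the $p$ normalized absolute values of $K$ above $v$. Let $S$ consist of these places and the archimedean places of $K$. The logarithms of the $S$-units form a cocompact lattice in the hyperplane of vectors with sum zero. So there are $S$-units $\xi_i$ with
\[
\log|\xi_i|_v=ni+O(1),\qquad\log|\tau^j\xi_i|_v=-i+O(1)\quad(1\leq j\leq n),
\]
and with bounded logarithms at the other places of $S$. The corresponding vectors \eqref{eq:Vchi} have the required properties.

(2) If $\chi=0$, the upper limit is at least $1$ by \eqref{eq:liouville}. So let $\chi\neq0$. After passing to a subsequence, the points are distinct and their Zariski closure $Z\subseteq\PP^n_{\lbar}$ is irreducible, of dimension $r$ with $1\leq r\leq p-2$. The variety $Z$ contains $e_0$. It is stable under the twisted Galois action whose fixed points are the $\chi$-rational points, and this action permutes the $e_j$ transitively. Hence $Z$ has the same multiplicity $\mu$ at every $e_j$.

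Lemma~\ref{lem:vertices} gives $\deg Z/\mu\geq p/(r+1)$. By Lemma~\ref{lem:MR}, applied in the twisted coordinates, the upper limit is at least
\[
\frac r{r+1}\Bigl(\frac p{r+1}\Bigr)^{1/r}
\geq\frac r{r+1}\Bigl(1+\frac1r\log\frac p{r+1}\Bigr)
>\frac r{r+1}\Bigl(1+\frac1r\Bigl(1-\frac{r+1}p\Bigr)\Bigr)=\frac np .
\]
There are finitely many possible $r$, so a suitable $c_p$ exists.

If $p=3$, then $Z$ is a curve through three non-collinear points. Intersecting it with the line through $e_0$ and $e_1$ gives $\deg Z\geq2\mu$. Lemma~\ref{lem:MR} then gives the bound $1$.
\end{proof}

\subsection{Finding twists over every number field}
Let $\pi$ be a root of $\pi^2-\pi+p=0$. Its conjugate is $1-\pi$. The elliptic curve $\C/\Z[\pi]$ has a model over $\overline\Q$, and multiplication by $\pi$ is an endomorphism of degree $p$. We can therefore fix a Galois number field $k$ containing $\pi$, an elliptic curve $B$ over $k$, and a $k$-endomorphism $\varphi$ of $B$ such that:
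\begin{itemize}
\item $\varphi^2-\varphi+p=0$, and $\varphi$ acts on the tangent space by $\pi$;
\item $\ker\varphi$, which has order $p$, is contained in $B(k)$;
\item $B(k)$ is infinite.
\end{itemize}
We identify $\ker\varphi$ with $\Gamma$.

Let $\ell$ be a finite extension of $k$. For $b\in B(\ell)$, choose $b'\in B(\lbar)$ with $\varphi(b')=b$, and put $\chi_b(\sigma)=\sigma(b')-b'$. This is a homomorphism $\Gal(\lbar/\ell)\to\Gamma$ which depends only on the class of $b$ in $B(\ell)/\varphi B(\ell)$. It vanishes exactly when this class is zero. It vanishes on the decomposition group of $v$ exactly when $b\in\varphi B(\ell_v)$.

\begin{lemma}\label{lem:kummer}
For each finite extension $\ell$ of $k$, only finitely many characters $\chi_b$ occur. If $v$ is archimedean or $\pi$ is a unit at $v$, then some $\chi_b$ is nonzero and split at $v$.
\end{lemma}

\begin{proof}
The first statement follows from the Mordell--Weil theorem. For the second we use the ratio $\#\coker\varphi/\#\ker\varphi$, which is multiplicative in short exact sequences and equals $1$ on finite groups.

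Modulo torsion, $B(\ell)$ is a $\Z[\pi]$-lattice of some rank $\rho\geq1$, on which $\varphi$ has determinant $p^\rho$ over $\Z$. Hence
\[
\#\bigl(B(\ell)/\varphi B(\ell)\bigr)=p^{\rho+1}\geq p^2.
\]
If $v$ is archimedean, then $\ell_v=\C$ and $\varphi$ is surjective on $B(\ell_v)$. If $v$ is finite, the formal logarithm identifies a subgroup of finite index in $B(\ell_v)$ with an ideal of $\OO_v$, on which $\varphi$ acts by the unit $\pi$. In that case $\#\bigl(B(\ell_v)/\varphi B(\ell_v)\bigr)=p$.

In both cases the map $B(\ell)/\varphi B(\ell)\to B(\ell_v)/\varphi B(\ell_v)$ has a nonzero kernel, as required.
\end{proof}

\subsection{The singular example}
Since $c_p>n/p$, we can fix a positive integer $m$ such that
\begin{equation}\label{eq:m}
mp\,c_p\geq q,\qquad\text{where }q=(m+2)n .
\end{equation}
For $p=3$ we take $m=4$ and $q=12$.

Let $Y$ be the weighted projective space $\PP(1,\dots,1,mp)$ of dimension $p$ over $k$, with coordinates $x_0,\dots,x_n,y$. The group $\Gamma$ acts by permuting the $x_j$ and fixing $y$. Put
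\[
T=x_0+\dots+x_n,\qquad N=x_0\cdots x_n,\qquad s=\frac{N^{m+1}-T^py}{Ny}.
\]
On $Y^\circ=\{N\neq0\}$ the numerator and denominator of $s$ have no common zero. So $s$ is a $\Gamma$-invariant morphism $Y^\circ\to\PP^1$.

Let $g\colon B\to\PP^1$ be the first coordinate of a Weierstrass equation, so that its only pole is the origin. Give
\[
\widetilde W=\{(c,b')\in Y^\circ\times B\mid s(c)=g(\varphi(b'))\}
\]
its reduced structure. Since $g\circ\varphi$ is finite and flat, $\widetilde W$ is finite over $Y^\circ$ and has pure dimension $p$. The group $\Gamma$ acts freely on $\widetilde W$ by $\gamma\cdot(c,b')=(\gamma\cdot c,\,b'+\gamma)$. The quotient $W^\circ=\widetilde W/\Gamma$ is finite over $Y^\circ/\Gamma$.

By Zariski's main theorem, $W^\circ$ is a dense open subset of a reduced projective scheme $W$ with a finite morphism
\[
\nu\colon W\longrightarrow Y/\Gamma
\]
extending this map. As $W^\circ$ is already proper over $Y^\circ/\Gamma$, we have $W^\circ=\nu^{-1}(Y^\circ/\Gamma)$.

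A power of the ample line bundle $\OO_Y(mp)$ descends to $Y/\Gamma$. Thus $\OO_Y(mp)$ defines an ample $\Q$-line bundle on $Y/\Gamma$, and we let $L$ be its pullback to $W$. If $(x,y)\in Y(\lbar)$ lies above $\nu(w)$, then up to a bounded function $h_L(w)$ is the height of the projective point
\begin{equation}\label{eq:hL}
(\text{all monomials of degree $mp$ in }x\ :\ y).
\end{equation}

It remains to define $\Sigma$. On the chart $T\neq0$ we normalize the coordinates by $T=1$ and write $u$ for the value of $N$. This chart is $\A^n\times\A^1$, with quotient $(\A^n/\Gamma)\times\A^1$. The points $e_j$ map to one rational point of $\A^n/\Gamma$, and we let $\mm$ be its ideal. We define $\Sigma\subset W$ to be the preimage under $\nu$ of the finite subscheme with ideal
\[
\bigl(\mm^q,\ y-u^{m+1}\bigr).
\]

If $w\in W(\ell)$ is $v$-adically close to $\Sigma$, then $\nu(w)$ has a unique lift $(x,y)$ with $T=1$ and $x$ close to $e_0$. We call $(x,y)$ the \emph{coordinates} of $w$. Both $u$ and $y$ lie in $\ell$, because they are $\Gamma$-invariant. The map $\A^n\to\A^n/\Gamma$ is \'etale at $e_0$, so
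\begin{equation}\label{eq:lambda}
\lambda_\Sigma(w)=\min\bigl\{q\,\lambda(x),\ -\log|y-u^{m+1}|_v\bigr\}+O(1).
\end{equation}
One of the two entries of the minimum may be infinite. From \eqref{eq:hL} we also get
\begin{equation}\label{eq:hlower}
h_L(w)\geq\max\{mp\,h(x),\ h(y)\}-O(1).
\end{equation}

\begin{proposition}\label{prop:upper}
Let $\ell$ be a finite extension of $k$. If $v$ is archimedean or $\pi$ is a unit at $v$, then
\[
\alpha(\Sigma,L)\leq\frac{m+1}{m+2}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:kummer}, there is a point $b=\varphi(b')$ of $B(\ell)$ such that $\chi_b$ is nonzero and split at $v$. Since $b\neq0$, the value $a=g(b)$ lies in $\ell$. Let $x=x^{(i)}$ be the $\chi_b$-rational points of Lemma~\ref{lem:twisted}(1), with $i$ large. The form $T$ takes values in $\ell$ on $V_{\chi_b}$, so we may represent $x$ by a vector of $V_{\chi_b}$ with $T=1$. Then $u$ is a nonzero element of $\ell$ which tends to zero. Put
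\[
y=\frac{u^{m+1}}{1+au}.
\]
We have $s(x,y)=a$, so $((x,y),b')$ lies on $\widetilde W$. Each $\sigma\in\Gal(\lbar/\ell)$ acts on this point as $\chi_b(\sigma)\in\Gamma$ does. Its image $w_i$ in $W^\circ$ is therefore $\ell$-rational. Since $\nu$ is finite, a subsequence of $\{w_i\}$ approximates $\Sigma$.

In homogeneous coordinates $y=N^{m+1}/(T^p+aN)$. After clearing this denominator, the entries of \eqref{eq:hL} are fixed forms of degree $(m+1)p$ in $x$. Hence
\[
h_L(w_i)\leq(m+1)p\,h(x)+O(1)=(m+1)\,npi+O(1).
\]
Next, $u$ vanishes to order $n$ at $e_0$, and
\[
y-u^{m+1}=-\frac{a\,u^{m+2}}{1+au}.
\]
So $-\log|y-u^{m+1}|_v\geq q\,\lambda(x)-O(1)$. By \eqref{eq:lambda},
\[
\lambda_\Sigma(w_i)=q\,\lambda(x)+O(1)=(m+2)\,npi+O(1).
\]
The proposition follows on taking the ratio.
\end{proof}

\begin{proposition}\label{prop:lower}
Over every finite extension $\ell$ of $k$, and at every place, $\alpha_{p-2}(\Sigma,L)\geq1$.
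\end{proposition}

\begin{proof}
Let $\{w_i\}$ approximate $\Sigma$, with Zariski closure of dimension at most $p-2$. Let $(x^{(i)},y_i)$ be the coordinates of $w_i$, and let $u_i$ be the corresponding value of $u$. By \eqref{eq:lambda} and \eqref{eq:hlower}, if $x^{(i)}\neq e_0$ for all $i$, then
\begin{equation}\label{eq:compare}
\alpha(\{w_i\},\Sigma,L)\geq\frac{mp}q\,\limsup_{i\to\infty}\frac{h(x^{(i)})}{\lambda(x^{(i)})}.
\end{equation}
After passing to a subsequence, we are in one of three cases.

\smallskip
\emph{Case 1: $u_i\neq0$ for all $i$.} Then $x^{(i)}\neq e_0$, and $w_i$ lies in $W^\circ$. So $w_i$ lifts to a point $((x^{(i)},y_i),b_i')$ of $\widetilde W(\lbar)$ whose $\Gamma$-orbit is Galois stable. It follows that $b_i=\varphi(b_i')$ lies in $B(\ell)$ and that $x^{(i)}$ is $\chi_{b_i}$-rational.

By Lemma~\ref{lem:kummer}, we may pass to a subsequence on which $\chi_{b_i}$ is constant. The map $Y\to Y/\Gamma$ is finite, so the Zariski closure of the $x^{(i)}$ has dimension at most $p-2$. Now Lemma~\ref{lem:twisted}(2), \eqref{eq:compare}, and \eqref{eq:m} give $\alpha(\{w_i\},\Sigma,L)\geq mp\,c_p/q\geq1$.

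\smallskip
\emph{Case 2: $u_i=y_i=0$ for all $i$.} Then $x^{(i)}\neq e_0$, because $w_i\notin\Sigma$. For large $i$, the $\Gamma$-orbit of $x^{(i)}$ is free and Galois stable. So $x^{(i)}$ is $\chi$-rational for some $\chi$. Since $u_i=0$, one of its coordinates vanishes, and \eqref{eq:Vchi} forces $\chi=0$. We conclude as in Case 1.

\smallskip
\emph{Case 3: $u_i=0$ and $y_i\neq0$ for all $i$.} Here $y_i$ is a nonzero element of $\ell$. By \eqref{eq:lambda}, \eqref{eq:liouville}, and \eqref{eq:hlower},
\[
\lambda_\Sigma(w_i)\leq-\log|y_i|_v+O(1)\leq h(y_i)+O(1)\leq h_L(w_i)+O(1).
\]
So again $\alpha(\{w_i\},\Sigma,L)\geq1$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{thm:fourfold} and \ref{thm:higher}]
Regard $W$ as a reduced projective scheme of pure dimension $p$ over $\Q$. Let $\ell$ be a finite extension of $k$ and $v$ a place of $\ell$. Since $k$ is Galois over $\Q$,
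\[
W\times_\Q\ell=\coprod_{\iota\colon k\to\ell}W\times_{k,\iota}\ell .
\]
An approximating sequence eventually lies in one of these pieces, and Proposition~\ref{prop:lower} applies to each of them. Both $\pi$ and $1-\pi$ occur as values of $\iota(\pi)$, and at a finite place at least one of them is a unit. So Proposition~\ref{prop:upper} applies to at least one piece. Thus for every $\ell\supseteq k$ and every $v$,
\[
\alpha(\Sigma,L)\leq\frac{m+1}{m+2},\qquad\alpha_{p-2}(\Sigma,L)\geq1 .
\]

Now apply Theorem~\ref{thm:smooth} with $R=1$, and with $\epsilon>0$ so small that $(1+\epsilon)\frac{m+1}{m+2}\leq\frac{m+2}{m+3}$. We obtain a smooth projective compactification $X$ of $\A^{p+1}$ over $\Q$ and an ample $\Q$-divisor $A$ such that, for all these $\ell$ and $v$,
\[
\alpha(P,A)\leq\frac{m+2}{m+3},\qquad\alpha_{p-2}(P,A)\geq1 .
\]
This is Theorem~\ref{thm:higher}, with $\eta=1/(m+3)$. Taking $p=3$ and $m=4$ gives Theorem~\ref{thm:fourfold}.
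\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alldim}]
Take $X$, $P$, $A$, and $k$ as in Theorem~\ref{thm:fourfold}. Polarize $X\times\PP^j$ by the sum of the pullbacks of $A$ and $\OO(1)$, and choose $P'\in\PP^j(\Q)$. Sequences in $X\times\{P'\}$ show that the approximation constant of $(P,P')$ is at most $\frac67$.

Consider a sequence on a curve which approximates $(P,P')$. If its projection to $X$ takes infinitely many values, then its constant is at least $1$ by Theorem~\ref{thm:fourfold}. Otherwise its projection to $\PP^j$ takes infinitely many values, and its constant is at least $1$ by \eqref{eq:liouville}.
\end{proof}

Granting Vojta's conjecture, \cite{LMS} and Corollary~\ref{cor:alldim} leave only one dimension undecided. Our construction does not reach it, because for $p=2$ the twisted projective spaces are themselves curves.

\begin{question}
Let $X$ be a smooth projective threefold over a number field, with a rational point $P$ and an ample divisor $A$. Does Conjecture~\ref{conj:coba} hold for $P$ and $A$ after a suitable finite extension of the ground field?
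\end{question}

\end{document}
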